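\documentclass[reqno,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Deg}{Deg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\title{Quasi-modularity of all genera without a mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

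Krawitz and Shen \cite{KS} proved the Landau-Ginzburg/Calabi-Yau correspondence in all genera for three elliptic orbifold lines. Together with the work of Milanov and Ruan \cite{MR}, their mirror theorems also say something about each side separately. Generating functions that are defined only as formal series extend over an algebraic moduli space, and they are quasi-modular there. Global mirror symmetry \cite{CR} predicts the same for every Calabi-Yau variety and every Landau-Ginzburg model. In this paper we show that, along a large class of deformations, the prediction follows from the axioms of a cohomological field theory. No mirror, ambient space or semisimplicity is assumed.

Let $k\supset\CC$ be a field. A \emph{conformal theory} over $k$ consists of
\begin{itemize}
\item[(1)] a finite-dimensional super vector space $V=\bigoplus_{d\geq0}V_d$, graded by rational numbers, with $V_0=k\one$ and a perfect pairing $\eta$ between $V_d$ and $V_{\hat c-d}$;
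\item[(2)] a cohomological field theory $\Omega$ on $V$, with flat unit $\one$, such that $\Omega_{g,n}(v_1,\dots,v_n)\in H^*(\M_{g,n})$ has complex degree $\hat c(g-1)+\sum\deg v_i$.
\end{itemize}
The Gromov-Witten theory of a connected projective orbifold with $c_1=0$ is conformal over its Novikov field. An FJRW theory \cite{FJR} whose grading satisfies (1) is conformal over $\CC$. An even class is \emph{marginal} if its degree is $1$, and \emph{relevant} if its degree lies strictly between $0$ and $1$. We write $\Omega_\tau$ for the theory shifted by $\tau$, and $\circ$ for the quantum product. The predictions of \cite{BCOV,YY,ABK,CR,CI} that concern the A-model alone can be summarized as follows.

\begin{conj}\label{conj}
Let $\Omega$ be one of these geometric theories. There is a parametrization $\tau=\tau(s)$ of its marginal deformations such that:
\begin{itemize}
\item[(1)] the quantum connection is algebraic in $s$;
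\item[(2)] a Feynman graph sum of the classes $\Omega_\tau$ is algebraic in $s$ in every genus, so that these classes lie in a finitely generated ring and satisfy a holomorphic anomaly equation;
\item[(3)] the classes $\Omega_\tau$ converge, continue analytically, and transform by the quantized monodromy.
\end{itemize}
\end{conj}

We consider the marginal directions that are sums of products of relevant classes. Fix relevant classes $\phi_1,\dots,\phi_{2\ell}$ of degrees $d_1,\dots,d_{2\ell}$. For $1\leq j\leq\ell$ put $j'=j+\ell$, and assume $d_j+d_{j'}=1$. Let $L_\tau(z)$ be the fundamental solution of the quantum connection, and set
\begin{equation}\label{eq:F}
F(s,z)=\Big[\exp\Big(-z\sum_{j}s_j\,\partial_{t_j}\partial_{t_{j'}}\Big)L_{\sum t_i\phi_i}(z)\Big]_{t=0}.
\end{equation}
By Lemma \ref{lm:flow}, $F=L_{\tau(s)}M(s,z)$, where $M$ is a polynomial in $z$ that is homogeneous of degree $0$ for $\deg z=1$. Moreover
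\[
\tau(s)=\sum_js_j\,\phi_j\circ\phi_{j'}+O(s^2)\in V_1[[s]],\qquad M\one=I_0(s)\one .
\]
Put $C(z)=M^*(-z)M(z)$ and $P=M\,(C(0)^{-1}C)^{-1/2}$. The \emph{Feynman sum} is
\begin{equation}\label{eq:hat}
\widehat\Omega=P^{-1}\cdot\big(I_0^{2-2g-n}\,\Omega_{\tau(s)}\big),
\end{equation}
where the dot is the sum over stable graphs recalled in Section 2. The series $\tau$, $I_0$ and $P$ depend only on genus zero. Our main result is the following.

\begin{thm}\label{thm:main}
For every conformal theory there is a polynomial $\Delta\in k[s]$ with $\Delta(0)\neq0$ such that the matrices $C$ and $F^{-1}\partial_{s_j}F$, and the classes $\widehat\Omega_{g,n}$ for all $g$ and all $n\geq1$, have coefficients in $k[s,\Delta^{-1}]$.
\end{thm}

\begin{thm}\label{thm:conv}
\begin{itemize}
\item[(1)] The algebra generated over $k[s,\Delta^{-1}]$ by the finitely many coefficients of $M^{\pm1}$ is stable under the $\partial_{s_j}$. It contains the coefficients of $\Omega_{\tau(s)}$ in all genera.
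\item[(2)] Put $P_+=P(0)^{-1}P$, where $P(0)=P|_{z=0}$. Then
\[
I_0^{2-2g-n}\,\Omega_\tau(P(0)v_1,\dots,P(0)v_n)=(P_+\cdot\widehat\Omega)(v_1,\dots,v_n).
\]
The right side is a polynomial in the coefficients of $P_+$, the propagators. Its derivative along $P_+\mapsto(1+r)P_+$ is given by the anomaly equation \eqref{eq:inf}.
\item[(3)] If $k=\CC$, then $\tau$, $M$ and all the classes $\Omega_{\tau(s)}$ converge on one neighborhood of $s=0$. They extend meromorphically to the universal cover of $\{\Delta\neq0\}$. A deck transformation $\gamma$ changes $I_0^{2-2g-n}\Omega_\tau$ by the action of the $R$-matrix $(\gamma^*M)M^{-1}$.
\end{itemize}
\end{thm}

Thus Conjecture \ref{conj} holds for every conformal theory over $\CC$ whose marginal classes are sums of products of relevant ones. This is the situation in \cite{KS}, where the point class is a product of two twisted sectors.

A Calabi-Yau manifold has no relevant classes. However, it can use those of a quotient. Let $Y$ be a connected smooth projective variety, of any dimension, with $c_1(Y)=0$ in $H^2(Y,\QQ)$. Let $G$ be a finite abelian group of automorphisms of $Y$, and $X=[Y/G]$. We regard the Gromov-Witten theories $\Omega^X$ and $\Omega^Y$ as conformal theories over the fraction field $k$ of the Novikov ring of $Y/G$, with curve classes taken modulo torsion.

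\begin{thm}\label{thm:cover}
Suppose that $\phi_j$ and $\phi_{j'}$ lie in the twisted sectors of $X$ labelled by $g_j$ and $g_j^{-1}$. Define $\tau(s)$ and $I_0$ from $\Omega^X$, and write $s_j=\lambda_j^2$. Then $\tau(s)\in H^2(Y)^G[[s]]$. There are a field $k'\supset k$, a nonzero $\Delta\in k'[\lambda]$ and a homogeneous $R$-matrix $P$ over $\Frac k'[[\lambda]]$ such that
\[
P^{-1}\cdot\big(I_0^{2-2g-n}\,\Omega^Y_{\tau(s)}\big)
\]
has coefficients in $k'[\lambda,\Delta^{-1}]$, in all genera and for all insertions in $H^*(Y)$.
\end{thm}

When there are enough twisted sectors, we obtain a Feynman rule for the usual series at the large volume limit.

\begin{thm}\label{thm:LV}
Suppose that $G$ acts trivially on $H^2(Y,\QQ)$, and that this space is spanned by divisors fixed pointwise by nontrivial elements of $G$. Let $\ell=b_2(Y)$. Let $\mathbb F$ be an algebraic closure of the field generated over $\CC$ by the coefficients of $\Omega^Y$. Then there are elements $\lambda_1,\dots,\lambda_\ell\in\mathbb F$ and $I_0\in\mathbb F^*$, a nonzero $\Delta\in\CC[\lambda]$, and a homogeneous $R$-matrix $P$ over $\mathbb F$, such that $P^{-1}\cdot(I_0^{2-2g-n}\Omega^Y)$ has coefficients in $\CC[\lambda,\Delta^{-1}]$. In particular, the Gromov-Witten potentials of $Y$ of all genera, with all their derivatives, lie in one finitely generated $\CC$-algebra.
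\end{thm}

Here $Y/G$ need not be toric or Fano, and $-K_{Y/G}$ need not be nef.

These theorems do not settle Conjecture \ref{conj} in full. They say nothing about marginal directions that are not reached by products. Some such restriction is forced on an axiomatic argument, since the WDVV equations put no condition on the prepotential of a Calabi-Yau threefold. Over a Novikov field our statements are algebraic, and we do not prove convergence at the large volume limit. We also do not bound the degrees of the rational functions.

\subsection{Relation to earlier work}

For generically semisimple theories, Teleman's theorem \cite{T} reduces the higher genera to genus zero, and a mirror then supplies the global structure. This is the setting of \cite{KS,MR} and of the extension to maximal quotients of Fermat varieties in \cite{IMRS}. For the quintic threefold, finite generation and the anomaly equations are due to Chang-Guo-Li \cite{CGL1,CGL2} and Guo-Janda-Ruan \cite{GJR}. Lei \cite{L} treated other one-parameter hypersurfaces. The recent preprints \cite{P1,P2} establish the Landau-Ginzburg/Calabi-Yau correspondence of all genera for the quintic. These works on threefolds use torus localization on moduli spaces built from the ambient space, and for their targets they give more precise results than ours. Theorem \ref{thm:main} uses no geometry of the target, and Theorem \ref{thm:cover} uses only a group action.

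Our method is to tensor $\Omega$ with the Gromov-Witten theory of a fixed Fano orbifold. We then shift by classes $\phi_i\otimes y_i$ of degree less than one. The result is polynomial in all its parameters for dimension reasons. It has a direct summand whose leading part is $\Omega_{\tau(s)}$, and this summand can be extracted by rational operations.

Section 2 recalls Givental's formalism. Section 3 explains how to split a theory along an idempotent. Theorems \ref{thm:main} and \ref{thm:conv} are proved in Section 4, and Theorems \ref{thm:cover} and \ref{thm:LV} in Section 5.

\subsection{Acknowledgements}

Several ideas below are borrowed. Chang-Guo-Li \cite{CGL1} obtained finite generation by placing the target inside a larger polynomial theory. Our coupling is a version of the Hubbard-Stratonovich transformation. Lemma \ref{lm:flow} is the reconstruction of Iritani \cite{I} and Givental \cite{Gi}. The splitting of Section 3 is used only as a tool; see \cite{T} for the semisimple case and \cite{KKPY} for quantum connections. The relation that proves it is a cohomological form of Voevodsky's nilpotence theorem \cite{V}.

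\section{A review of Givental's formalism}

\subsection{Cohomological field theories}

In Sections 2 and 3 the base ring is any commutative $\QQ$-algebra. The state space is a finitely generated projective super module with a perfect pairing $\eta$. Operators and shifts are even, and Koszul signs are omitted. A \emph{CohFT} is a system of $S_n$-equivariant maps $\Omega_{g,n}:V^{\otimes n}\to H^*(\M_{g,n})$, $n\geq1$, that satisfy the gluing axioms. We assume that the product $\circ$ defined by $\Omega_{0,3}$ has an identity $\one$. We do not require $\one$ to be a flat unit unless we say so.

For $T\in V[[z]]$ put
\[
(\delta_T\Omega)_{g,n}(v_1,\dots,v_n)=\pi_*\Omega_{g,n+1}(v_1,\dots,v_n,T(\psi_{n+1})).
\]
The shift $\Omega_\tau=\sum_m\frac1{m!}\pi_*\Omega_{g,n+m}(\,\cdot\,,\tau,\dots,\tau)$ satisfies $\partial_a\Omega_\tau=\delta_a\Omega_\tau$. If the unit is flat, then $\delta_\one\Omega=0$ and $\delta_{z\one}\Omega=(2g-2+n)\Omega$. The last identity also recovers the classes with $n=0$.

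\subsection{The $R$-matrix action}

An \emph{$R$-matrix} from $(V,\eta)$ to $(\widetilde V,\tilde\eta)$ is an isomorphism $R(z):V[[z]]\to\widetilde V[[z]]$ with $\tilde\eta(R(-z)v,R(z)w)=\eta(v,w)$. The CohFT $R\cdot\Omega$ on $\widetilde V$ is the sum over stable graphs with $\Omega$ at the vertices, $R^{-1}(\psi_i)$ on the legs, and
\[
\frac{\eta^{-1}-(R^{-1}(\psi)\otimes R^{-1}(\psi'))\,\tilde\eta^{-1}}{\psi+\psi'}
\]
on the edges. This is a left action \cite[Section 2]{PPZ}. We never include a translation in it. In \eqref{eq:hat}, and in Theorems \ref{thm:cover} and \ref{thm:LV}, the source of $P$ carries the pairing $\eta(P(0)\,\cdot\,,P(0)\,\cdot\,)$.

If $r^*(-z)=-r(z)$, the infinitesimal action of $r$ is
\begin{equation}\label{eq:inf}
\begin{split}
r^\natural\Omega(v_1,\dots,v_n)={}&-\sum_i\Omega(\dots,r(\psi_i)v_i,\dots)\\
&+\sum_\Gamma\frac{\mathrm{gl}_{\Gamma*}}{|\mathrm{Aut}\,\Gamma|}\,\Omega_\Gamma\Big(v_1,\dots,v_n,\frac{r(\psi)\otimes1+1\otimes r(\psi')}{\psi+\psi'}\eta^{-1}\Big).
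\end{split}
\end{equation}
Here $\Gamma$ runs over the stable graphs with one edge.

\begin{df}
Let $\theta$ be a derivation of the base ring, acting on $V$ and preserving $\eta$. We say that $\Omega$ is \emph{flat with data} $(T,A)$ if
\[
\theta\Omega=\delta_T\Omega+r^\natural\Omega,\qquad A=z^{-1}\,T(0)\circ{}+r(z).
\]
\end{df}

\begin{lm}\label{lm:gauge}
If $\Omega$ is flat with data $(T,A)$, then $R\cdot\Omega$ is flat with data $(RT,\ \theta R\,R^{-1}+RAR^{-1})$. The same holds when $\theta$ is the operator $\Deg$, which multiplies a cohomology class by its complex degree and acts on $R$ as $z\partial_z$.
\end{lm}

This is the cycle version of a standard fact. It is proved in the appendix.

\subsection{The mirror map}

The fundamental solution is defined by
\[
\partial_aL_\tau=-z^{-1}L_\tau\,(a\circ_\tau),\qquad L_0=1 .
\]
It satisfies $L_\tau^*(-z)L_\tau(z)=1$. Fix even vectors $\varphi_i$, and write $x_i=-z\partial_{t_i}$.

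\begin{lm}\label{lm:flow}
Let $\mathcal P=\sum c_{ij}x_ix_j$, where the $c_{ij}$ are formal variables. Then
\[
\exp(-\mathcal P/z)\,L_{\sum t_i\varphi_i}=L_\tau B
\]
with $B\in\End(V)[z][[t,c]]$, $B\equiv1$ modulo $c$, and $\tau\equiv\sum t_i\varphi_i+\sum c_{ij}\varphi_i\circ_t\varphi_j$ modulo $c^2$. The pair $(\tau,B)$ respects every grading and symmetry of the data.
\end{lm}

\begin{proof}
We have $x_i(L_\tau B)=L_\tau(\partial_i\tau\circ{}-z\partial_i)B$. Hence $\mathcal P(L_\tau B)=L_\tau(b\circ B+zB_1)$, where $b=\sum c_{ij}\partial_i\tau\circ\partial_j\tau$ and $B_1$ is a differential expression in $\tau$ and $B$ with no pole in $z$. Solve $\dot\tau=b$ and $\dot B=-B_1$ order by order in $c$, starting from $(\sum t_i\varphi_i,1)$. Then $L_\tau B$ satisfies $\frac{d}{d\mathrm t}(L_\tau B)=-z^{-1}\mathcal P(L_\tau B)$. Evaluate at time $\mathrm t=1$.
\end{proof}

For \eqref{eq:F}, give $t_i$ the weight $1-d_i$. Then $x_i$ has weight $d_i$ and $s_j$ has weight $0$. This gives the homogeneity of $\tau(s)$ and $M$ stated in the introduction.

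\section{Splitting of all genera}

Let $e$ be an even idempotent of $(V,\circ)$. Put $\bar e=\one-e$, $V'=e\circ V$ and $V''=\bar e\circ V$. A list of insertions from $V'\cup V''$ is \emph{mixed} if both summands occur. The CohFT is \emph{split} if it vanishes on all mixed lists. Its restriction to $V'$ is then a CohFT, which we call the \emph{summand}.

\begin{thm}\label{thm:split}
There is an $R$-matrix with $R(0)=1$ such that $R\cdot\Omega$ is split. Its construction commutes with base change, and it gives $R=1$ if $\Omega$ is already split.

Suppose also that $J\subset V''$ is a direct summand, and that $\Omega$ vanishes whenever one insertion lies in $J$ and another in $J^\perp$. Then $R$ is the identity on $J$.
\end{thm}

\subsection{Genus-0 splitting}

The mixed three-point classes vanish. Assume that the mixed classes of genus zero with fewer than $n$ points vanish, where $n\geq4$. By the gluing axiom, a mixed $n$-point class $\alpha$ restricts to zero on every boundary divisor. These divisors generate $H^*(\M_{0,n})$, so $\alpha$ has top degree. We identify it with its integral.

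Take $a,b\in V'$ and $c,d\in V''$. Integrate $\Omega_{0,n+1}(a,b,c,d,\dots)$ over the WDVV relation $(ab|cd)=(ac|bd)$. Only divisors with a three-pointed component contribute, and we get
\[
\alpha(a\circ b,c,d,\dots)+\alpha(a,b,c\circ d,\dots)=0 .
\]
With $d=\bar e$, this reduces the number of insertions from $V'$ to one. Using it twice with $b=e$ gives $\alpha(a,c,d,\dots)=\alpha(a,c\circ d,\bar e,\dots)$. Hence all mixed $n$-point classes vanish as soon as the numbers $\alpha(a,c,\bar e,\dots,\bar e)$ do.

Let $r=z^{n-3}r_0$ satisfy $r^*(-z)=-r(z)$, with $r_0$ exchanging $V'$ and $V''$. On the list $(a,c,\bar e,\dots,\bar e)$, only the first leg contributes to \eqref{eq:inf}, and
\begin{equation}\label{eq:test}
\int_{\M_{0,n}}r^\natural\Omega(a,c,\bar e,\dots,\bar e)=-\eta(r_0a,c).
\end{equation}
Define $r_0$ by $\eta(r_0a,c)=\alpha(a,c,\bar e,\dots,\bar e)$. For degree reasons, $\exp(r)$ does not change the genus-0 classes with fewer than $n$ points, and it changes those with $n$ points by $r^\natural\Omega$. So it removes the mixed $n$-point classes. We let $R$ be the product of these factors over all $n$, which converges $z$-adically.

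For the last assertion of the theorem, suppose that the factors constructed so far fix $J$. Their product preserves $J^\perp$, and its edge bivector lies in $J^\perp\otimes J^\perp$. Consider a graph with one leg in $J$ and another in $V'\subset J^\perp$. The vertex that carries the first leg also has a half-edge in $J^\perp$, so it vanishes. Hence $\alpha(a,c,\bar e,\dots,\bar e)=0$ for $c\in J$, and the next factor fixes $J$ as well.

\subsection{Higher genus splitting}

It remains to show that a CohFT which is split in genus zero is split. Suppose not. Among the nonzero homogeneous components of mixed classes, choose one of minimal genus $g\geq1$, then of minimal cohomological degree $\nu$, and then with the minimal number $n$ of points. Call it $\alpha=\Omega^{(\nu)}_{g,n}(v_1,\dots,v_n)$, with $v_1\in V'$ and $v_2\in V''$.

The component of degree $\nu$ of any mixed class of genus $g$ has two properties.
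\begin{itemize}
\item[(a)] It restricts to zero on the boundary divisors whose vertices all have genus less than $g$.
\item[(b)] Consider a stratum formed by rational trees attached to a vertex of genus $g$. The restriction to it is pulled back from that vertex. It equals $\Omega_g^{(\nu)}$, evaluated after multiplying together the insertions on each tree.
\end{itemize}
Property (a) follows from the choice of $g$. In (b), a mixed tree gives zero on both sides. Otherwise the vertex of genus $g$ is mixed and contributes degree at least $\nu$, so the trees contribute only in degree zero. By (a), (b) and the choice of $n$, the class $\alpha$ vanishes on the whole boundary.

Add $m$ points, and put
\[
\beta=\Omega^{(\nu)}_{g,n+m}(v_1,\dots,v_n,e,\dots,e),\qquad Z=\prod_{j=n+1}^{n+m}(D_{1j}-D_{2j}).
\]
Here $D_{ij}$ is the sum of the divisors on which $i$ and $j$ lie on a rational tail. Let $\mathcal C\to\mathcal M^{rt}_{g,n}$ be the family of smooth genus-$g$ components. On $\mathcal M^{rt}_{g,n+m}$, the class $Z$ is pulled back from the $m$-th fiber power of $\mathcal C$. There it is the $m$-th external power of the difference of two sections. This difference has degree zero on the fibers, so it lies in the first step of the Leray filtration. Its $m$-th power lies in the $m$-th step, which is zero for $m>2(3g-3+n)$.

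Fix such an $m$. By \cite[Corollaire 8.2.8]{D}, $Z$ is a sum of classes pushed forward from the divisors in (a). Therefore $\beta Z=0$.

Now expand $Z$. Each monomial is pushed forward from strata as in (b). If the monomial contains some $D_{2j}$, then $e$ and $v_2$ lie on the same tree, and $\beta$ restricts to zero. For the monomial $\prod_jD_{1j}$, all the new points lie on the tree of $v_1$, and $\beta$ has the same restriction as $\pi^*\alpha$. Thus
\[
0=\pi_*(\beta Z)=\alpha\cdot\pi_*\prod_jD_{1j}=\alpha .
\]
This contradiction proves Theorem \ref{thm:split}.

\subsection{Splitting in families}

\begin{lm}\label{lm:block}
If $\Omega$ is split and $\delta_T\Omega+r^\natural\Omega$ vanishes on mixed lists, then $r$ preserves $V'$ and $V''$.
\end{lm}

\begin{proof}
The term $\delta_T\Omega$ and the diagonal part of $r$ contribute nothing on mixed lists. Apply \eqref{eq:test} to the lowest off-diagonal term of $r$.
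\end{proof}

Let $\Theta$ be a CohFT with flat unit on $W[[\xi]]$, where $\xi$ is a finite set of variables. Put $\theta=\sum\xi_i\partial_{\xi_i}$, and suppose that $\theta\Theta=\delta_a\Theta$ for some $a\in W[[\xi]]$. Let $R=1+O(z)$ split $\Theta$ along an idempotent $e$. Denote the summand by $(W',\Theta')$, and its state space at $\xi=0$ by $V$. Put
\[
p=(e\,\circ)R:W[[z,\xi]]\to W'[[z]].
\]

\begin{lm}\label{lm:family}
Assume that, at $\xi=0$, the operator $a\,\circ$ is nilpotent and $p\,(a\,\circ)=0$. Then a solution $\Phi\in\mathrm{Hom}(W,V)((z))[[\xi]]$ of
\begin{equation}\label{eq:Phi}
\theta\Phi=-z^{-1}\Phi\,(a\,\circ)
\end{equation}
is determined by its value at $\xi=0$. The solution with initial value $p|_{\xi=0}$ exists and has the form $\Phi=S\Psi p$. Here $\Psi$ is an $R$-matrix from $W'$ to $V[[\xi]]$, we have $S=1+O(z^{-1})$, and both are the identity at $\xi=0$. The CohFT $\Xi=\Psi\cdot\Theta'$ satisfies
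\begin{equation}\label{eq:system}
T=-zS^{-1}\theta\Phi(\one),\qquad\theta\Xi=\delta_T\Xi,\qquad\theta S=-z^{-1}S\,(T(0)\,\circ),
\end{equation}
where $T\in V[[z,\xi]]$ and the last product is that of $\Xi$.
\end{lm}

\begin{proof}
Uniqueness holds order by order in $\xi$, because $m+z^{-1}(a\,\circ)|_{\xi=0}$ is invertible for $m\geq1$.

Choose a frame in which the pairing and the decomposition $W'\oplus W''$ are constant. By Lemma \ref{lm:gauge}, $R\cdot\Theta$ is flat with some data $(Ra,A)$. By Lemma \ref{lm:block}, $A$ is block diagonal. So $\Theta'$ is flat with data $(p(a),A')$, where $A'$ is the first block. The assumption says that $A'$ vanishes at $\xi=0$.

Solve $\theta\cG=-\cG A'$ with $\cG|_{\xi=0}=1$, and take the Birkhoff factorization $\cG=S\Psi$. We have $\cG^*(-z)\cG(z)=1$, and by uniqueness of the factorization the same holds for both factors. The map $\Phi=\cG p$ solves \eqref{eq:Phi}.

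By Lemma \ref{lm:gauge}, $\Xi$ is flat with data $(T,-S^{-1}\theta S)$, where $T=\Psi p(a)$. The second entry contains only negative powers of $z$, so its part $r$ is zero. Finally $ST=\Phi(a)=-z\theta\Phi(\one)$.
\end{proof}

\section{Rationality theorem of all genera}

We return to a conformal theory $\Omega$ over $k$. Fix an integer $N$ with $Nd_i>1$ for all $i$. Equivalently, $d_i+1/N<1$ for all $i$. On any graded state space, $\mu$ denotes the degree operator minus half the top degree.

\subsection{An auxiliary Fano orbifold}

Blow up a point of $\mathbb P^2$. Let $E$ be the exceptional curve and $H$ the class of a line. Let $\cZ_0$ be the $N$-th root stack of this surface along two distinct lines that miss $E$. Let $y,y'$ be the units of the twisted sectors of age $1/N$ over these lines.

An effective class has the form $m(H-E)+m'E$ with $m,m'\geq0$, and we record it by $\ve^mq^{m'}$. Since $c_1=(1+2/N)H-E$, the variables $\ve$ and $q$ have the positive weights $2/N$ and $1$. Except when counting weights, we set $q=\sqrt{-1}$.

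Let $\Lambda$ be the Gromov-Witten theory \cite{AGV} of $\cZ=\cZ_0^\ell$, with state space $U$. By the product formula \cite{AJT}, it is a tensor power. In the $j$-th factor we write $\ve_j,H_j,y_j,y_{j'}$ for $\ve,H,y,y'$. Put $h=\sum H_j$. Let $\iota:\EE=E^\ell\to\cZ$ be the inclusion, and let $J=\ker\iota^*\subset U$. The subspace $J$ contains all twisted sectors, and $J^\perp$ is the image of $\iota_*$.

First take $\ve=0$. A connected curve with $h\cdot\beta=0$ that meets $\EE$ lies in $\EE$. So $\Lambda$ vanishes when one insertion lies in $J$ and another in $J^\perp$. On $\cZ_0$ we have $E\circ E=qE-\mathrm{pt}$. Hence
\[
e_0=q^{-1}E-q^{-2}\mathrm{pt}
\]
is an idempotent that spans an ideal, with $\eta(e_0,e_0)=1$ and $E\circ e_0=qe_0$. On the complementary ideal, $E$ and $H$ are nilpotent. Put $e=e_0^{\otimes\ell}$. Then $c_1\circ$ has the simple eigenvalue $-\ell q$ on $e$.

Let $R^\Lambda$ be the matrix of Theorem \ref{thm:split} for $e$. It fixes $J$, so $R^\Lambda-1$ has image in $J^\perp$. Since $\iota^*$ is onto,
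\begin{equation}\label{eq:local}
R^\Lambda=1+\iota_*\rho(z)\iota^*,\qquad\rho\in z\End(H^*(\EE))[[z]].
\end{equation}
Identify $ke$ with $k$. The summand $\Lambda'$ has rank one, and its classes lie in $1+H^{>0}$. The projection $p^\Lambda=(e\,\circ)R^\Lambda$ factors through $\iota^*$. Also $H_j\circ$ is the cup product, so it is nilpotent and $p^\Lambda(H_j\circ)=0$.

The dimension axiom says that $\Deg\Lambda=\delta_{\ell z\one-c_1}\Lambda+(-\mu)^\natural\Lambda$. By Lemmas \ref{lm:gauge} and \ref{lm:block}, there is a scalar $b(z)\in z^{-1}k[[z]]$ with
\begin{equation}\label{eq:b}
p^\Lambda\,(z\partial_z+\mu+z^{-1}c_1\circ)=(z\partial_z+b)\,p^\Lambda .
\end{equation}

Now let $\ve$ be formal, and shift $\Lambda$ by $\sum\tilde t_iy_i$. By the divisor equation, Lemma \ref{lm:family} applies with $\xi=(\ve,\tilde t)$ and $a=h+\sum\tilde t_iy_i$. Let $\Phi^\Lambda$ be the resulting solution.

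\begin{lm}\label{lm:aux}
We have $\Phi^\Lambda(\one)=\exp(-u/z)\,w$, where $w\in k[[\ve,\tilde t,z]]$ has constant term $1$, and
\[
u=u_0(\ve)+\sum_j\kappa_j(\ve)\,\tilde t_j\tilde t_{j'}+u_+ .
\]
Here $u_0(0)=0$, each $\kappa_j$ is a nonzero series, and each monomial $\tilde t^\alpha$ of $u_+$ has $\sum\alpha_id_i>1$.
\end{lm}

\begin{proof}
The summand has rank one, so \eqref{eq:system} gives $S=\exp(-u/z)$. We put $w=\Psi p(\one)$.

The series $\ve_j\partial_{\ve_j}\Phi^\Lambda+z^{-1}\Phi^\Lambda(H_j\circ)$ solves \eqref{eq:Phi}, by flatness of the quantum connection. It vanishes at $\xi=0$, hence identically. Therefore $\ve_j\partial_{\ve_j}u=\chi(H_j)$, where $\chi$ is the character of the quantum product on the summand.

Consider a stable map to $\cZ_0$ of degree $H\cdot\beta=m$. For each of the two root line bundles, the ages at the markings add up to $m/N$ modulo $\mathbb Z$. This gives an action of $(\mathbb Z/N)^{2\ell}$ that preserves the equation and the initial value of $\Phi^\Lambda$. So a monomial $\ve^m\tilde t^\alpha$ occurs in $u$ only if $\alpha_j\equiv\alpha_{j'}\equiv m_j$ modulo $N$. Since $Nd_i>1$, the only such $\tilde t^\alpha$ with $\sum\alpha_id_i\leq1$ are $1$ and the $\tilde t_j\tilde t_{j'}$.

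To show that $\kappa_j\neq0$, we may take $\ell=1$. At $\ve=0$ we have $\chi(E)=q$ and $\chi(J)=0$ for all $\tilde t$. The product $H\circ E$ is divisible by $\ve$. Modulo $J$, the coefficient of $\ve\tilde t_1\tilde t_2$ in it is $\langle H,E,\mathrm{pt},y,y'\rangle_{0,5,H-E}\,\one$, by the dimension axiom. This invariant equals $\langle\mathrm{pt},y,y'\rangle_{0,3,H-E}$. It is nonzero, since exactly one curve of class $H-E$ passes through a general point, and the corresponding twisted map is unobstructed. Hence the coefficient of $\ve\tilde t_1\tilde t_2$ in $\chi(H)=\chi(H\circ E)/\chi(E)$ is nonzero.
\end{proof}

\subsection{The coupled theory}\label{sec:coupled}

Apply Lemma \ref{lm:flow} to $\Omega\otimes\Lambda$. Use the vectors $\phi_i\otimes\one$ and $\one\otimes y_i$, with coordinates $t_i$ and $\tilde t_i$, and take $\mathcal P=\sum_i\lambda_ix_i\tilde x_i$. Setting $t=\tilde t=0$, we obtain a point $\sigma$ and a matrix $B$. The shift of a tensor product by $t\otimes\one+\one\otimes\tilde t$ is the tensor product of the shifts \cite{Ka}. So
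\begin{equation}\label{eq:sigma}
L_\sigma B=\big[\exp(-\mathcal P/z)\,(L_t\otimes L^\Lambda_{\tilde t})\big]_{t=\tilde t=0}.
\end{equation}

Give $\lambda_i$ the weight $1-d_i-1/N>0$. Then $\sigma$ has total weight $1$, $B$ has total weight $0$, and all of $\lambda,\ve,q,z$ have positive weight. It follows that $\sigma$ and $B$ are polynomials, and that $B\one=\one$. The classes of
\[
\Theta=(\Omega\otimes\Lambda)_\sigma
\]
are polynomials for the same reason.

From now on set $\lambda_{j'}=\lambda_j$, $\xi=(\ve,\lambda)$ and $s_j=\kappa_j(\ve)\lambda_j^2$. We have $\theta\Theta=\delta_a\Theta$ with $a=h+\theta\sigma$. The connection $\theta-z^{-1}a\,\circ$ commutes with
\[
\cD=z\partial_z+\mu+z^{-1}\mathsf{Eu}\,\circ,\qquad\mathsf{Eu}=c_1(\cZ)+(1-\deg)\sigma .
\]
At $\xi=0$, the matrix $R_0=1\otimes R^\Lambda$ splits $\Theta$ along $\one\otimes e$. Write $p_0=1\otimes p^\Lambda$ for the projection. By Section 4.1, the following hold at $\xi=0$.
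\begin{itemize}
\item[(H1)] The summand is $\Omega\otimes\Lambda'$, with state space $V$. The operator $a\,\circ$ is nilpotent, and $p_0\,(a\,\circ)=0$.
\item[(H2)] We have $p_0\cD=(z\partial_z+\mu_V+b)p_0$. The operator $\mathsf{Eu}\,\circ$ has no common eigenvalue on the summand and its complement.
\end{itemize}

By flatness, the solution of \eqref{eq:Phi} with initial value $p_0$ is $\Phi=(1\otimes\Phi^\Lambda|_{\tilde t=0})L_\sigma$. Likewise $\Phi^\Lambda=\Phi^\Lambda|_{\tilde t=0}\,L^\Lambda_{\tilde t}$. The operator $\exp(-\mathcal P/z)$ replaces $\tilde t_i$ by $\tilde t_i+\lambda_ix_i$. Hence \eqref{eq:sigma} gives
\[
\Phi B(v\otimes\one)=\big[\Phi^\Lambda(\one)|_{\tilde t_i=\lambda_ix_i}\,L_tv\big]_{t=0}.
\]
Grade $V((z))$ by $\deg z=1$, now giving $\xi$ degree zero. Then $[x^\alpha L_tv]_{t=0}$ has degree $\deg v+\sum\alpha_id_i$. Put $w_0=w(\ve,0,0)$. For homogeneous $v$, Lemma \ref{lm:aux} yields
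\begin{equation}\label{eq:key}
\Phi B(v\otimes\one)=\exp(-u_0/z)\big(w_0F(s,z)v+\text{terms of higher degree}\big).
\end{equation}
In particular:
\begin{itemize}
\item[(H3)] $\Phi(\one)=\exp(-u_0/z)\big(w_0I_0L_{\tau(s)}\one+\text{terms of positive degree}\big)$.
\end{itemize}

\subsection{The leading part of the summand}\label{sec:leading}

This subsection uses only the polynomiality of $\Theta$ and $\cD$, the equation $\theta\Theta=\delta_a\Theta$, its compatibility with $\cD$, and (H1)--(H3). We will apply it again in Section 5.

An operator on $V((z))$ is \emph{filtered} if it does not lower degrees. Its \emph{leading part} is the component that preserves degrees. A CohFT on $V$ is \emph{filtered} if its classes have complex degree at least $\hat c(g-1)+\sum\deg v_i$. Its \emph{leading part} is the component of exactly that degree. The action of a filtered $R$-matrix preserves filtered theories and commutes with taking leading parts.

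Lift the idempotent to $e(\xi)$ over $k[[\xi]]$. Split $\Theta$ by applying first $R_0$ and then Theorem \ref{thm:split}. The second matrix is the identity at $\xi=0$. Let $\Theta'$ be the summand and $p$ the projection. Since $\delta_\one\Theta=0$, we may apply Lemma \ref{lm:family} with $a-(\theta u_0)\one$ in place of $a$. This multiplies the solution by $\exp(u_0/z)$. We obtain $S$, $\Psi$ and $\Xi=\Psi\cdot\Theta'$ with
\[
S\Psi p=\exp(u_0/z)\,\Phi .
\]

\begin{lm}\label{lm:leading}
The operator $S$ is filtered, with leading part $L_{\tau(s)}$. The theory $\Xi$ is filtered, with leading part $(w_0I_0)^{2-2g-n}\Omega_{\tau(s)}$.
\end{lm}

\begin{proof}
The system \eqref{eq:system} determines $(T,S,\Xi)$ order by order in $\xi$, from the initial value of $\Xi$ and the series $\exp(u_0/z)\Phi(\one)$. By (H1), the initial value is filtered with leading part $\Omega$. By (H3) and induction, $T$ has degree at least $1$, and $S$ and $\Xi$ are filtered.

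The leading parts solve the same system, with initial value $\Omega$ and the series $w_0I_0L_\tau\one$. By the dilaton equation, a solution of that system is
\[
T=w_0I_0\,\theta\tau-z\,\theta(w_0I_0)\one,\qquad S=L_\tau,\qquad\Xi=(w_0I_0)^{2-2g-n}\Omega_\tau .
\]
The lemma follows by uniqueness.
\end{proof}

In particular, $S$ and $S^{-1}$ are polynomials in $z^{-1}$. Put $k'=\Frac k[[\ve]]$, so that $k'(\lambda)\subset\hat k=\Frac k[[\xi]]$. By $\cO$ we denote a ring $k'[\lambda,\Delta^{-1}]$. We will enlarge $\Delta$ finitely many times.

\begin{lm}\label{lm:rational}
The idempotent $e(\xi)$, the projection $p$ and the theory $\Theta'$ are defined over $\cO$. There is an isomorphism $\cE:V[[z]]\to W'[[z]]$ over $\cO$ such that $\Psi\cE$ is filtered.
\end{lm}

\begin{proof}
The difference $\Phi\cD-(z\partial_z+\mu_V+b)\Phi$ is linear over $k((z))[[\xi]]$ and solves \eqref{eq:Phi}. It vanishes at $\xi=0$ by (H2), so it is zero. Hence $\cD-b-u_0/z$ descends through $p$ to an operator $\cD'$ on $W'((z))$, and
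\begin{equation}\label{eq:D}
\cD'=(S\Psi)^{-1}(z\partial_z+\mu_V)(S\Psi).
\end{equation}
The operator $\cD'$ has at most a simple pole in $z$. Its coefficient of $z^{-1}$ is therefore conjugate to that of $S^{-1}(z\partial_z+\mu_V)S$. The latter coefficient raises degrees, because $S$ is filtered, so it is nilpotent.

It follows that $\mathsf{Eu}\,\circ$ has a single eigenvalue on $W'$, and that this eigenvalue lies in $k[[\ve]]$. By (H2), it does not occur on the complement. So $e(\xi)\circ$ is a spectral projector of a matrix over $k'[\lambda]$, for an eigenvalue in $k'$. It is thus defined over some $\cO$. The same holds for $p$ and $\Theta'$, since Theorem \ref{thm:split} commutes with base change. It then holds for $\cD'$.

By \eqref{eq:D}, the map $S\Psi$ carries the eigenspaces of $\cD'$ over $\hat k$ to the homogeneous parts of $V((z))$. These eigenspaces are finite-dimensional and are cut out by linear equations over $k'(\lambda)$. So they are defined over $k'(\lambda)$. Since $S^{\pm1}$ are filtered, the preimage under $\Psi$ of the degree filtration of $V[[z]]$ is defined over $k'(\lambda)$ too.

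Each step of this filtration contains $z^mW'[[z]]$ for large $m$. Fix a homogeneous basis of $V$. For each basis vector $v$, choose $\cE v$ in the step $\deg v$, of the same parity, polynomial in $z$ and rational over $k'(\lambda)$. We require these vectors to form a basis modulo $z$. This is an open condition, and it can be met over $\hat k$, so it can be met over $k'(\lambda)$. Finally enlarge $\Delta$.
\end{proof}

\begin{lm}\label{lm:final}
Let $\cE$ be any isomorphism as in Lemma \ref{lm:rational}, and let $M_\cE$ be the leading part of $\Psi\cE$. Define $C_\cE$ and $P_\cE$ from $M_\cE$ as in the introduction. Then $C_\cE$ and $P_\cE^{-1}\cdot(I_0^{2-2g-n}\Omega_{\tau(s)})$ have coefficients in $\cO$.
\end{lm}

\begin{proof}
The reduction of $\Psi\cE$ modulo $z$ is a filtered automorphism of $V$, so $M_\cE$ is invertible. The matrix $K=\cE^*(-z)\cE(z)$ is defined over $\cO$. It equals $(\Psi\cE)^*(-z)(\Psi\cE)(z)$, so it is filtered with leading part $C_\cE$.

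Put $\cE_1=\cE\,(K(0)^{-1}K)^{-1/2}$. Then $\cE_1^*(-z)\cE_1(z)=K(0)$, so $\cE_1$ is an $R$-matrix over $\cO$. Hence
\[
\cE_1^{-1}\cdot\Theta'=(\Psi\cE_1)^{-1}\cdot\Xi
\]
is defined over $\cO$, and so is each of its homogeneous components. By Lemma \ref{lm:leading}, its leading part is $w_0^{2-2g-n}\,P_\cE^{-1}\cdot(I_0^{2-2g-n}\Omega_\tau)$. The scalar $w_0$ is a unit of $k'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Take $\cE v=pB(v\otimes\one)$. This map is defined over $\cO$. It is the identity modulo $(\xi,z)$, so it is invertible after enlarging $\Delta$. By \eqref{eq:key}, $\cG=S\Psi\cE$ is filtered with leading part $w_0F$. Hence $\Psi\cE$ is filtered, and $M_\cE=w_0M$. Lemma \ref{lm:final} shows that $C$ and $\widehat\Omega$ have coefficients in $\cO$.

Next, $\partial_{\lambda_j}\Phi=-z^{-1}\Phi\,(\partial_{\lambda_j}\sigma\,\circ)$. Therefore
\[
\cG^{-1}\partial_{\lambda_j}\cG\,v=\cE^{-1}p\,(\partial_{\lambda_j}-z^{-1}\partial_{\lambda_j}\sigma\,\circ)B(v\otimes\one)
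\]
is defined over $\cO$. Its leading part is $2\kappa_j\lambda_jF^{-1}\partial_{s_j}F\,v$. After inverting the $\lambda_j$, the matrices $F^{-1}\partial_{s_j}F$ have coefficients in $\cO$ as well.

It remains to descend to $k$. Every coefficient $f$ in question lies in $k[[s]]$, and it lies in $\cO$ after the substitution $s_j=\kappa_j\lambda_j^2$. Take the product of $\Delta$ over all sign changes of $\lambda$. This gives one polynomial $\Delta_1\in k'[s]$ with $f\in k'[s,\Delta_1^{-1}]$ for all $f$.

A series over $k$ that is rational over $k'$ is rational over $k$, by linear algebra. Its reduced denominator does not vanish at $0$, and it divides a power of $\Delta_1$. Up to scalars, only finitely many irreducible polynomials over $k$ divide $\Delta_1$. The product of those that do not vanish at $0$ is the required $\Delta$. \qed

\subsection{Convergence and quasi-modularity}

We now prove Theorem \ref{thm:conv}. Put $A_j=F^{-1}\partial_{s_j}F$. From $F=L_\tau M$ we get
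\[
\partial_{s_j}M=MA_j+z^{-1}(\partial_{s_j}\tau\,\circ)M .
\]
The polar part of this identity expresses $\partial_{s_j}\tau\,\circ$ through $M(0)^{\pm1}$ and $A_j$. So the algebra in (1) is stable under differentiation. It contains $I_0^{\pm1}$ and the coefficients of $P^{\pm1}$. Inverting \eqref{eq:hat} gives
\begin{equation}\label{eq:inverse}
I_0^{2-2g-n}\Omega_\tau=P\cdot\widehat\Omega,
\end{equation}
which proves (1). Part (2) follows from \eqref{eq:inverse} and the group law.

Let $k=\CC$. By homogeneity we may set $z=1$ in $F$. Then $F$ solves a finite linear system that is holomorphic on $\{\Delta\neq0\}$. So it converges and extends to the universal cover. The factorization $F=L_\tau M$ is a factorization into block triangular matrices, and the factors are rational functions of $F$. This gives the convergence and continuation of $\tau$ and $M$, and by (1) those of $\Omega_\tau$.

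Finally, $C$ and $\widehat\Omega$ are single-valued. Hence $(\gamma^*P)P^{-1}=(\gamma^*M)M^{-1}$ is an $R$-matrix, and \eqref{eq:inverse} gives the transformation law. \qed

\section{Feynman rule of all genera for Calabi-Yau manifolds}

\subsection{Proof of Theorem \ref{thm:cover}}

The dual group of $G$ acts on the genus-0 theory of $X$ through the labels of the sectors. The operator in \eqref{eq:F} is invariant under this action. So $\tau(s)$ lies in the untwisted sector $H^*(Y)^G$.

Choose $N$ divisible by $|G|$. The quotient of the two root line bundles on $\cZ_0$ is $N$-torsion. It defines an \'etale $\mathbb Z/N$-cover, with monodromy $1$ at $y$ and $-1$ at $y'$. Let $Z\to\cZ$ be the product of these covers. Let the $j$-th generator of $(\mathbb Z/N)^\ell$ act on $Y$ by $g_j$, and put
\[
\cY=[(Y\times Z)/(\mathbb Z/N)^\ell].
\]
This is a flat $Y$-bundle over $\cZ$, and $c_1(\cY)$ is pulled back from $\cZ$. The map $\varpi:\cY\to X\times\cZ$ is an \'etale $G$-cover. We use the Novikov variables of $X\times\cZ$ for $\cY$.

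\smallskip
\noindent\textbf{Genus zero.}
Let $W_0\subset H^*_{CR}(X)\otimes U$ be the span of the sectors on which the monodromy of $\varpi$ is trivial. Consider a genus-0 twisted curve with all markings in these sectors. Since $G$ is abelian, the pullback of the cover to this curve is trivial. The lifts to $\cY$ therefore form a $G$-torsor over the moduli space, and the obstruction theories agree.

It follows that $\varpi^*$ multiplies the pairing and the genus-0 classes on $W_0$ by $|G|$. Its image is the $G$-invariant part of $H^*_{CR}(\cY)$. So $\varpi^*$ preserves quantum products at points of $W_0$. The same argument for $Y\to X$ shows that $L_{\tau(s)}\one$ is the same for $X$ and for $Y$.

By \cite{AJT}, the theory of $X\times\cZ$ is $\Omega^X\otimes\Lambda$. Let $\sigma$ be the point constructed for it in Section \ref{sec:coupled}. Each $\phi_i\otimes y_i$ lies in $W_0$, so $\sigma\in W_0[\xi]$ by symmetry. Define
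\[
\Theta=\Omega^{\cY}_{\varpi^*\sigma}.
\]
As before, $\Theta$ is polynomial in $\xi$ by the dimension axiom. It satisfies $\theta\Theta=\delta_a\Theta$ with $a=\varpi^*(h+\theta\sigma)$, and it has the compatible operator $\cD$. We check (H1)--(H3) with $\Omega=\Omega^Y$.

\smallskip
\noindent\textbf{The summand at $\xi=0$.}
The subvariety $\EE$ is simply connected and has no stacky points. Over an analytic neighborhood of $\EE$, the bundle $\cY$ is thus isomorphic to $Y\times\cZ$. Write $\iota$ for the inclusion of $Y\times\EE$ into either space.

At $\xi=0$, a class with one insertion $\iota_*v$ involves only curves in $Y\times\EE$. It is given by a formula in $v$ and the restrictions $\iota^*$ of the other insertions. This formula is the same for $\cY$ and for $Y\times\cZ$, and so is the operator $\iota^*\iota_*$. We call any expression of this kind \emph{local}.

On both spaces put $R_0=1+\iota_*(1\otimes\rho)\iota^*$, with $\rho$ as in \eqref{eq:local}. The condition that $R_0$ be an $R$-matrix follows from
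\[
\rho^*(-z)+\rho(z)+\rho^*(-z)\,\iota^*\iota_*\,\rho(z)=0,
\]
which holds because $R^\Lambda$ is an $R$-matrix. The edge bivector of $R_0$ is $\iota_*\otimes\iota_*$ applied to the same bivector in both cases. Also $R_0^{-1}$ preserves the image of $\iota_*$. So in a graph with a leg in this image, every vertex has a half-edge in this image. Hence the classes of $R_0\cdot\Theta$ with such a leg are local.

The idempotent $e$ lies in the image of $\iota_*$, so multiplication by it is local. On both spaces its ideal is a copy of $H^*(Y)$ inside the image of $\iota_*$, and the projection $p_0$ is the same function of $\iota^*$. On $Y\times\cZ$ the map $\iota^*$ is onto, and $R_0=1\otimes R^\Lambda$ splits the theory with summand $\Omega^Y\otimes\Lambda'$. By locality, $R_0$ splits $\Theta$ at $\xi=0$ with the same summand. The operator $a\,\circ$ is the cup product with $h$ there, and $\iota^*h=0$. This proves (H1).

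The operator $\iota^*\cD$ is local too, so the identity in (H2) follows from \eqref{eq:b}. In $U$ we have $(c_1+\ell q)\circ e=0$. Moreover $c_1+\ell q$ is inverted on the complementary ideal by a polynomial in $c_1$. These identities pass to $\cY$ through $\varpi^*$, which completes (H2).

\smallskip
\noindent\textbf{The unit.}
Let $\Phi^{\cY}$ and $\Phi^{X\times\cZ}$ be the two solutions of \eqref{eq:Phi}. On $W_0$, the maps $\Phi^{\cY}\varpi^*$ and $\Phi^{X\times\cZ}$ satisfy the same equation. They have the same initial value, which takes values in $H^*(Y)^G[[z]]$. So they are equal, and (H3) for $\cY$ follows from (H3) for $X\times\cZ$.

Lemmas \ref{lm:rational} and \ref{lm:final} now apply. Take $P=P_\cE$, adjoin the $\sqrt{\kappa_j}$ to $k'$, and rescale $\lambda_j$ so that $s_j=\lambda_j^2$. \qed

\subsection{Proof of Theorem \ref{thm:LV}}

Let $D_j$ be the $G$-orbit of a prime divisor fixed pointwise by some $g_j\neq1$. Choose $D_1,\dots,D_\ell$ to form a basis of $H^2(Y,\QQ)$. Let $\phi_j$ and $\phi_{j'}$ be the fundamental classes of $D_j$ in the sectors $g_j$ and $g_j^{-1}$. Their ages add up to $1$, and their Chen-Ruan product is a nonzero multiple of $[D_j]$. So the quantum products $\phi_j\circ\phi_{j'}$ form a basis of $H^2(Y,k)$, and $s\mapsto\tau(s)$ is a formal isomorphism.

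Apply Theorem \ref{thm:cover}, and replace $k'$ by its algebraic closure. By construction this field has the cardinality of the continuum. Let $\mathcal Q\subset\Frac k'[[\lambda]]$ be the $k'$-algebra generated by $\lambda$, $\Delta^{-1}$, $I_0^{\pm1}$ and the coefficients of $P^{\pm1}$. It is finitely generated, and it contains the coefficients of $\Omega^Y_\tau$.

Let $\mathbb A$ be the $\QQ$-algebra generated by the coefficients of $\Omega^Y$ in rational bases. These are series in the Novikov variables $Q$. By the divisor equation, $\Omega^Y_\tau(Q)=\Omega^Y(Q\exp\tau)$. So $f(Q)\mapsto f(Q\exp\tau)$ defines a homomorphism
\begin{equation}\label{eq:taylor}
\mathbb A\otimes_\QQ k'\longrightarrow\mathcal Q .
\end{equation}

We claim that it is injective. Order the curve classes by an ample degree, and break ties lexicographically. A finite-dimensional subspace of $\mathbb A$ has a basis $f_i$ with distinct lowest monomials $Q^{\beta_i}$. Choose polynomials $p_j$ with $p_j(\beta_i)=\delta_{ij}$. The determinant of the matrix $p_j(\partial_\tau)f_i(Q\exp\tau)|_{\tau=0}$ has lowest monomial $Q^{\sum\beta_i}$, so it is nonzero. Hence the $f_i(Q\exp\tau)$ are linearly independent over $k'$, as claimed.

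By the Nullstellensatz, the inverse of \eqref{eq:taylor} on its image extends to a homomorphism from $\mathcal Q$ to an algebraic closure of $\Frac(\mathbb A\otimes k')$. Choose an isomorphism of abstract fields $k'\cong\CC$. It identifies this algebraic closure with $\mathbb F$ and is the identity on $\mathbb A$. The resulting homomorphism $\mathcal Q\to\mathbb F$ sends $\Omega^Y_\tau$ to $\Omega^Y$. The images of $\lambda$, $\Delta$, $I_0$ and $P$ have the required property.

The image of $\mathcal Q$ is a finitely generated $\CC$-algebra containing $\mathbb A$. By the divisor equation, $\mathbb A$ is stable under the derivations $Q\partial_Q$. \qed

\appendix
\section{Proof of Lemma \ref{lm:gauge}}

The statement is clear when $R$ is independent of $z$. So let $R=\exp(x)$ with $x(0)=0$. Such a matrix does not change the product $\circ$. Write $dR$ and $dx^\natural$ for the derivatives of the maps $\Omega\mapsto R\cdot\Omega$ and $\Omega\mapsto x^\natural\Omega$, which are polynomial in each $(g,n)$. The group law gives
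\[
\theta(R\cdot\Omega)=(\theta R\,R^{-1})^\natural(R\cdot\Omega)+dR(\theta\Omega).
\]
This also holds for $\Deg$, because the codimension of each node cancels the denominator $\psi+\psi'$. It remains to compute the last term.

Put $a=T(0)$ and $\tilde x=x/z$. We claim that
\begin{equation}\label{eq:comm}
\delta_T(x^\natural\Omega)=dx^\natural(\delta_T\Omega)-\delta_{xT}\Omega+[a\,\circ,\tilde x]^\natural\Omega .
\end{equation}
The term $-\delta_{xT}\Omega$ comes from the leg $n+1$. All other differences between $\delta_T(x^\natural\Omega)$ and $dx^\natural(\delta_T\Omega)$ are supported where the point $n+1$ lies on a three-pointed rational component. There $T(\psi_{n+1})=a$. They are of three kinds.
\begin{itemize}
\item[(1)] Comparing $\psi_i$ with $\pi^*\psi_i$ on a leg gives $-\Omega(\dots,a\circ\tilde x(\psi_i)v_i,\dots)$.
\item[(2)] The divisor on which $i$ and $n+1$ collide gives $\Omega(\dots,\tilde x(\psi_i)(a\circ v_i),\dots)$.
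\item[(3)] Regard the edge bivector as the operator $\mathsf e(\psi,\psi')=\frac{x(\psi)+x^*(\psi')}{\psi+\psi'}$. Comparing the cotangent classes at the two branches of the node gives
\[
(a\,\circ)\frac{\mathsf e(\psi,\psi')-\mathsf e(0,\psi')}{\psi}+\frac{\mathsf e(\psi,\psi')-\mathsf e(\psi,0)}{\psi'}(a\,\circ)=\frac{[a\,\circ,\ \tilde x(\psi)-\tilde x^*(\psi')]}{\psi+\psi'}.
\]
\end{itemize}
Items (1) and (2) are the leg terms of $[a\,\circ,\tilde x]^\natural\Omega$, and (3) is its edge term. This proves \eqref{eq:comm}.

Now put $R_t=\exp(tx)$, $\Omega^t=R_t\cdot\Omega$ and $r_t=R_tAR_t^{-1}-z^{-1}a\,\circ$. Consider
\[
\Upsilon_t=\delta_{R_tT}\Omega^t+r_t^\natural\Omega^t .
\]
We have $\dot r_t=[x,r_t]-[a\,\circ,\tilde x]$. The group law gives $dr^\natural(x^\natural\Omega)-dx^\natural(r^\natural\Omega)=[r,x]^\natural\Omega$. Together with \eqref{eq:comm}, these identities yield $\dot\Upsilon_t=dx^\natural(\Upsilon_t)$. The family $dR_t(\Upsilon_0)$ satisfies the same linear equation with the same initial value. Hence $dR(\theta\Omega)=\Upsilon_1$, which is the assertion. \qed

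\end{document}
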